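# Separatrix Connections and Finite-Time Blow-Up for the Defocusing Cubic and Quintic Wave Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing wave equation $-\partial_t^2u+\Delta u=|u|^{p-1}u$ for complex-valued $u$ and odd $p$. We prove that smooth, compactly supported data can blow up in finite time for the cubic equation in every dimension $d\ge6$, for the quintic equation in every dimension $d\ge5$, and for every odd $p\ge7$ in every dimension $d\ge4$. The powers previously known were $p=7$ and $p\ge17$.

By a theorem of Shao, Wei and Zhang, it suffices to construct smooth self-similar implosions of a relativistic fluid. These are special separatrix connections of a reversible planar system. We give a general criterion for such connections in the unfolding of a saddle-node, and we verify it by an elementary analysis of one quadratic recursion.

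## 1. Introduction and main results

A basic question for nonlinear waves is whether a repulsive nonlinearity can create a singularity. The standard model is
$$
-\partial_t^2u+\Delta u=|u|^{p-1}u,\qquad u:[0,T)\times\mathbb R^d\to\mathbb C, \tag{1.1}
$$
where $p\ge3$ is odd. Its conserved energy is positive. For $d\ge3$ the energy is supercritical when $p>1+4/(d-2)$. Global regularity in the subcritical and critical ranges goes back to Jörgens, Struwe, Grillakis, and Shatah and Struwe; see [13]. In the supercritical range, global results for large data are conditional. For instance, Bulut [4] proved that a solution of the cubic equation in dimension $d\ge6$ is global provided that its critical Sobolev norm stays bounded.

Tao [16] constructed singularities for defocusing systems with a specially designed potential. Merle, Raphaël, Rodnianski and Szeftel [10, 11] obtained blow-up for the defocusing Schrödinger equation from smooth implosions of a compressible fluid; see also [2]. Shao, Wei and Zhang [14, 15] developed a relativistic version of this mechanism. They proved blow-up for (1.1) when $d=4$, $p\ge29$, and when $d\ge5$, $p\ge17$. Buckmaster and Chen [3] then treated $d=4$, $p=7$, with computer assistance. To our knowledge, no blow-up solution of the cubic or quintic equation (1.1) was known in any dimension.

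The mechanism leads to a planar problem. Put
$$
k:=d-1,\qquad \ell:=1+\frac4{p-1},\qquad \beta_*:=\frac{k}{\ell+\sqrt\ell}.
$$
Write $u=\rho e^{i\Phi}$, neglect the second derivatives of $\rho$, and take $\Phi$ to be $(T-t)^{1-\beta}$ times a function of $Z=r/(T-t)$. The neglected terms are of lower order when $\beta>1$. The velocity $v=\Phi_r/\Phi_t$ then satisfies
$$
\Delta_Z\frac{dv}{dZ}=\Delta_v,\qquad
\begin{aligned}
\Delta_v&:=(1-v^2)\big[\beta\ell(1-v^2)Z-kv(1-vZ)\big],\\
\Delta_Z&:=Z\big[(1-Zv)^2-\ell(v-Z)^2\big].
\end{aligned}\tag{1.2}
$$
A global solution must cross the sonic curve $\Delta_Z=0$ at a node, where a typical orbit is only finitely differentiable. The difficulty is to find $\beta\in(1,\beta_*)$ for which the crossing is smooth and the orbit leaves on the correct side of a nearby saddle.

Our main results are the following.

**Theorem 1.1 (Finite-time blow-up).** *Assume one of the following:*

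- *(i) $p=3$ and $d\ge6$;*
- *(ii) $p=5$ and $d\ge5$;*
- *(iii) $p\ge7$ is odd and $d\ge4$.*

*Then there are complex-valued data in $C_c^\infty(\mathbb R^d)$ for which the smooth solution of (1.1) becomes unbounded in finite time.*

**Theorem 1.2 (Analytic imploding profiles).** *Let $(d,p)$ be $(6,3)$, $(5,5)$, or $(4,p)$ with $p$ odd and $7\le p\le27$. There is a sequence $\beta_j\in(1,\beta_*)$, with $\beta_j\to\beta_*$, such that the following hold for $\beta=\beta_j$.*

- *(i) Equation (1.2) has an odd real-analytic solution $v:\mathbb R\to(-1,1)$.*
- *(ii) For $Z>0$ one has $v<Z$ and $Zv<1$. The function $\Delta_Z(Z,v(Z))$ has exactly one positive zero, and this zero is simple.*

**Remark 1.1.** The pairs in Theorem 1.1 are exactly those with $\beta_*>1$, so they exhaust the range of the blow-up criterion recalled in Proposition 2.1 below. They include every supercritical pair with $d\ge4$ and odd $p$, except $(4,5)$ and $(5,3)$. We do not settle these two pairs, the dimension $d=3$, or the case of real-valued $u$.

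Our use of symmetry and a barrier in Section 4 draws on the separatrix method that Cao, Sadri, Tang and Wang [5] used for reversible Liénard systems. They reduce by symmetry to a scalar orbit equation, blow up a degenerate equilibrium along parabolas, and confine a separatrix with barriers. A global transition is then located by following that separatrix as one parameter varies. In [5] the parameter moves the separatrix monotonically, so the critical value is unique. Here it turns the complex difference of two separatrices around the origin, which produces infinitely many critical values.

The complex time that we use comes from the theory of confluent singular points [7, 12]. The relation between a divergent center manifold and smooth crossings of a node appears in [10] and was studied in [3, 8].

Section 2 recalls the result of Shao, Wei and Zhang and states a general connection theorem, which is proved in Section 3. Section 4 analyzes the equilibria of (1.2) and the orbit issuing from $Z=0$. Section 5 shows that the relevant center manifold diverges. Section 6 completes the proofs.

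## 2. Preliminary results

The passage from the profile equation to the wave equation is the content of the following result.

**Proposition 2.1 (Shao, Wei and Zhang [14, 15]).** *Let $d\ge4$ and let $p\ge3$ be odd. Suppose that, for some $\beta\in(1,\beta_*)$, equation (1.2) has a solution $v:[0,\infty)\to(-1,1)$ of the form $v(Z)=Z\varphi(Z^2)$ with $\varphi\in C^\infty([0,\infty))$. Then there are complex-valued data in $C_c^\infty(\mathbb R^d)$ for which (1.1) has no global smooth solution. The hypothesis holds when $d=4$ and $p\ge29$.*

We shall bring (1.2) to the form
$$
x(x-\delta)\frac{dy}{dx}=H(x,y,\delta),\qquad \delta\ge0. \tag{2.1}
$$
For $\delta=0$ this equation has a saddle-node over $x=0$. For small $\delta>0$ it has a saddle over $x=0$ and a node over $x=\delta$. We impose the following conditions.

- **(i)** $H$ is holomorphic near $(0,\kappa,0)$, where $\kappa>0$, and is real for real arguments. Moreover, $H(0,\kappa,0)=0$ and $\lambda:=H_y(0,\kappa,0)>0$.
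- **(ii)** For small $\delta\ge0$, $y_\delta$ is a real solution whose value at a fixed small $x_1>0$ depends continuously on $\delta$. The solution $y_0$ is positive on $(0,x_1]$ and tends to $\kappa$ as $x\to0^+$.
- **(iii)** $y_0$ has no holomorphic extension to a neighborhood of $x=0$.

**Theorem 2.1 (Analytic connections through the node).** *Under conditions (i)–(iii), there is a sequence $\delta_j\to0^+$ such that the following hold for $\delta=\delta_j$.*

- *(a) Equation (2.1) has a positive bounded solution $\sigma_\delta$ on $(0,\delta)$.*
- *(b) For some $x_*\in(0,\delta)$, the solution $y_\delta$ continues through $x=\delta$ to a positive real-analytic solution on $[x_*,x_1]$, and $y_\delta(x_*)>\sigma_\delta(x_*)$.*

**Remark 2.1.** Condition (iii) holds whenever the formal power series solution of (2.1) with $\delta=0$ and constant term $\kappa$ diverges. Neither the asymptotics of its coefficients nor a separate study of resonant nodes is needed.

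## 3. Proof of Theorem 2.1

We first construct a trapping disc in complex time. We then continue the saddle separatrix to the far side of the node and compare it with $y_\delta$.

Put
$$
\chi_\delta(\tau):=\frac{\delta}{1-e^{\delta\tau}}\quad(\delta>0),\qquad \chi_0(\tau):=-\frac1\tau .
$$
Since $\chi_\delta'=\chi_\delta(\chi_\delta-\delta)$, the substitution $x=\chi_\delta(\tau)$ turns (2.1) into
$$
\frac{dy}{d\tau}=H(\chi_\delta(\tau),y,\delta). \tag{3.1}
$$
The negative real axis corresponds to $x>\delta$. For $\delta>0$, the line $\operatorname{Im}\tau=\pi/\delta$ corresponds to $0<x<\delta$. In both cases the node lies at $\operatorname{Re}\tau=-\infty$.

In the strip $|\operatorname{Im}z|\le\pi$ one has $|1-e^z|\ge C^{-1}\min\{|z|,1\}$. Hence $|\chi_\delta(\tau)|\le C(|\tau|^{-1}+\delta)$ on
$$
\Omega_\delta:=\{\tau:\ |\tau|\ge L/2,\ |\operatorname{Im}\tau|\le\pi/\delta\},
$$
where the second restriction is void for $\delta=0$. Choose $\varepsilon\in(0,\kappa)$ small, then $L$ large, and then $\delta_0\in(0,\pi/L)$ small. We can arrange that
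$$
|H_y(\chi_\delta(\tau),y,\delta)-\lambda|\le\frac\lambda{10},\qquad
|H(\chi_\delta(\tau),\kappa,\delta)|\le\frac{\lambda\varepsilon}{10} \tag{3.2}
$$
for $0\le\delta\le\delta_0$, $\tau\in\Omega_\delta$, and $y$ in the disc $K:=\{|y-\kappa|\le\varepsilon\}$.

By condition (ii), we can also arrange that $y_\delta$ is defined and positive on $[\chi_\delta(-L),x_1]$, and that its value at $\chi_\delta(-L)$ lies in $K$. Until the end of this section, solutions are regarded as functions of $\tau$. We call a direction $e^{i\theta}$ *admissible* if $|\theta-\pi|\le\pi/4$.

**Lemma 3.1 (Trapping disc).** *Along a segment in $\Omega_\delta$ with admissible direction, a solution of (3.1) that starts in $K$ remains in $K$. The distance between two such solutions decreases at least by the factor $e^{-\lambda t/2}$ over length $t$. On a ray in $\Omega_\delta$ arriving from infinity with admissible direction, there is exactly one solution with values in $K$.*

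*Proof.* Let $t$ be arc length. On $\partial K$, (3.2) gives
$$
\frac{d}{dt}|y-\kappa|\le\lambda\varepsilon\Big(-\frac1{\sqrt2}+\frac15\Big)<0 .
$$
The difference $z$ of two solutions in $K$ satisfies
$$
\frac{dz}{d\tau}=h(\tau)z,\qquad |h-\lambda|\le\frac\lambda{10}, \tag{3.3}
$$
where $h$ is the mean of $H_y$ over the segment joining their values. Since $\operatorname{Re}(e^{i\theta}h)\le-\lambda/2$, the contraction follows.

On a ray, start a solution with value $\kappa$ at distance $t$ from the endpoint, and let $t\to\infty$. The contraction gives convergence of these solutions and uniqueness of the limit. ∎

**Lemma 3.2 (The separatrix for $\delta=0$).** *Let $\sigma_0$ be the solution with values in $K$ on the ray $-L+e^{i\pi/4}[0,\infty)$. Then $\sigma_0(-L)\ne y_0(-L)$.*

*Proof.* Let
$$
S:=\{\tau:\ \operatorname{Im}\tau\ge0,\ |\operatorname{Re}\tau|+\operatorname{Im}\tau\ge L\}.
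$$
For $\tau\in S$, the ray $\tau+e^{i\pi/4}[0,\infty)$ stays at distance at least $L/\sqrt2$ from the origin. Define $\sigma_0(\tau)$ by Lemma 3.1 applied to this ray.

The approximations in that lemma are holomorphic in $\tau$ and converge uniformly near $S$. Thus $\sigma_0$ is holomorphic with values in $K$. It satisfies (3.1) in one complex direction, and hence in every direction.

On the ray $[L,\infty)$, both $\sigma_0$ and its conjugate are solutions with values in $K$. Therefore $\sigma_0$ is real there.

Suppose that $\sigma_0(-L)=y_0(-L)$. Then $\sigma_0=y_0$ on $(-\infty,-L]$, so $\sigma_0$ is real on this half-line too. By Schwarz reflection, $\sigma_0$ extends to a bounded holomorphic function near $\tau=\infty$. This is a holomorphic extension of $y_0$ to $x=0$, contrary to condition (iii). ∎

**Lemma 3.3 (Continuation of the separatrix).** *For $0<\delta\le\delta_0$, equation (3.1) has a holomorphic solution $\sigma_\delta$, with values in $K$, on the union of the line $\operatorname{Im}\tau=\pi/\delta$ and the region*
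$$
W_\delta:=\{0\le\operatorname{Im}\tau\le\pi/\delta,\ \ \operatorname{Im}\tau-\operatorname{Re}\tau\ge L\}.
$$
*It is real on that line, and $\sigma_\delta(-L)$ is continuous on $0\le\delta\le\delta_0$.*

*Proof.* Lemma 3.1 gives a unique solution with values in $K$ on the line. It is real because the equation is real there.

The region $W_\delta\subset\Omega_\delta$ is swept by segments that leave the line in the admissible direction $e^{5\pi i/4}$. Continuing along them gives the holomorphic extension.

For continuity, we follow $\sigma_\delta$ along the line and then along the segment that ends at $-L$. By Lemma 3.1, up to an error $2\varepsilon e^{-\lambda t/2}$, the value $\sigma_\delta(-L)$ is determined by the last part of this path of length $t$. For fixed $t$, that part and the equation on it depend continuously on $\delta$, including at $\delta=0$. ∎

*Proof of Theorem 2.1.* Part (a) follows from Lemma 3.3, since $\varepsilon<\kappa$.

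Put $\tau_\delta:=-L+(-1+i)\pi/\delta$. Continue $y_\delta$ from $-L$ along the segment to $\tau_\delta$, and from each point of this segment horizontally to the left. All these directions are admissible. We obtain a holomorphic solution with values in $K$ on
$$
V_\delta:=\{0\le\operatorname{Im}\tau\le\pi/\delta,\ \ \operatorname{Re}\tau+\operatorname{Im}\tau\le-L\}\subset W_\delta .
$$

Let $z_\delta:=y_\delta-\sigma_\delta$. By Lemmas 3.2 and 3.3, after decreasing $\delta_0$, the number $z_\delta(-L)$ is nonzero and continuous on $[0,\delta_0]$. It therefore has a bounded continuous argument $\vartheta(\delta)$. By (3.3),
$$
\Theta(\delta):=\vartheta(\delta)+\operatorname{Im}\int_{-L}^{\tau_\delta}h(\tau)\,d\tau
$$
is an argument of the nonzero number $z_\delta(\tau_\delta)$. It is continuous for $\delta>0$, and
$$
\Theta(\delta)\ge\vartheta(\delta)+\frac{\pi\lambda}{\delta}\Big(1-\frac{\sqrt2}{10}\Big)\longrightarrow+\infty\qquad\text{as }\delta\to0^+ .
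$$
Hence there are $\delta_j\to0^+$ with $\Theta(\delta_j)=2\pi j$ for all large $j$.

For these parameters, $y_\delta(\tau_\delta)$ is real and larger than $\sigma_\delta(\tau_\delta)$. Thus $y_\delta$ is real on both horizontal edges of $V_\delta$. Reflection in these edges extends it to a bounded function of period $2\pi i/\delta$ on a left half-plane.

It is consequently a holomorphic function of $e^{\delta\tau}=(x-\delta)/x$ near zero, that is, of $x$ near $\delta$. This proves (b) with $x_*=\chi_\delta(\tau_\delta)$. ∎

## 4. Local analysis of equilibria

Throughout this section we assume $\beta_*>1$ and $1<\beta\le\beta_*$. We put
$$
\omega:=\ell^{-1/2},\quad m:=\beta\ell,\quad m_*:=\frac{k}{1+\omega},\quad A:=k+1-m>0,\quad B:=\ell-m<0 .
$$
Thus $m=m_*$ corresponds to $\beta=\beta_*$.

### 4.1. The reversible system

For $0<Z<1$ and $|v|<1$, let
$$
s:=\operatorname{artanh}Z,\qquad \zeta:=\frac1Z,\qquad w:=\frac{Z-v}{1-Zv}=\tanh(s-\operatorname{artanh}v).
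$$
The identities
$$
1-w^2=\frac{(1-Z^2)(1-v^2)}{(1-Zv)^2},\qquad Z-w=\frac{v(1-Z^2)}{1-Zv}
$$
transform (1.2) into
$$
\frac{d}{ds}\operatorname{artanh}v=\frac{m(1-w^2)-k(1-w\zeta)}{1-\ell w^2}. \tag{4.1}
$$
Equivalently,
$$
\frac{dw}{ds}=\frac{(1-w^2)N}{1-\ell w^2},\qquad \frac{d\zeta}{ds}=1-\zeta^2,\qquad N(w,\zeta):=A-Bw^2-kw\zeta . \tag{4.2}
$$
The solution curves are orbits of
$$
\dot w=(1-w^2)N,\qquad \dot\zeta=(1-\zeta^2)(1-\ell w^2), \tag{4.3}
$$
which is reversible under $(w,\zeta)\mapsto(-w,-\zeta)$. The line $\zeta=1$ is invariant. The sonic line $w=\omega$ contains the equilibrium
$$
P_1=(\omega,\zeta_1),\qquad \zeta_1:=\frac{k-m(1-\omega^2)}{k\omega}.
$$
Here $\zeta_1\ge1$, with equality exactly when $m=m_*$.

**Lemma 4.1 (The equilibrium on $\zeta=1$).** *The function $N(\cdot,1)$ has a unique zero $w_2\in[\omega,1)$. It is positive on $[0,w_2)$ and negative on $(w_2,1]$. The number $\delta:=\ell w_2^2-1$ is an analytic local coordinate for $m$ and vanishes at $m_*$. Put $P_2:=(w_2,1)$.*

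- *(a) If $m<m_*$, then $\delta>0$ and $P_2$ is a hyperbolic saddle.*
- *(b) If $m=m_*$, then $P_2=P_1$ is semi-hyperbolic.*

*In both cases the stable manifold of $P_2$ lies on $\zeta=1$.*

*Proof.* The function $N(\cdot,1)$ is convex because $B<0$, and
$$
N(0,1)=A>0,\qquad N(\omega,1)=k\omega(\zeta_1-1)\ge0,\qquad N(1,1)=1-\ell<0 .
$$
This gives the unique zero, with $N_w(P_2)<0$. Since $N_m=-(1-w^2)<0$, we have $dw_2/dm<0$.

The Jacobian of (4.3) at $P_2$ is triangular. Its eigenvalues are $(1-w_2^2)N_w(P_2)<0$, in the direction of $\zeta=1$, and $2\delta$. ∎

### 4.2. Reduction by symmetry and blow-up

The invariants $X=w^2$ and $Y=w\zeta$ of the symmetry satisfy, after multiplication of the vector field by $w$,
$$
\dot X=2X(1-X)N,\qquad \dot Y=Y(1-X)N-(Y^2-X)(1-\ell X).
$$
Define
$$
\xi:=1-\ell w^2,\quad n:=\frac N{k\omega},\quad g:=\frac1{\ell-1}=\frac{p-1}4,\quad \kappa:=\frac{1+g}k,\quad b:=\frac{B\omega}k .
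$$
Then
$$
X=\omega^2(1-\xi),\qquad 1-X=(1-\omega^2)(1+g\xi),\qquad Y=\omega(\zeta_1+b\xi-n).
$$
Substitution gives the orbit equation
$$
2(1-\xi)(1+g\xi)\,n\frac{dn}{d\xi}=n\Lambda(\xi)-n^2\big(1+(g+\kappa)\xi\big)-\kappa\,\xi\,\Pi(\xi), \tag{4.4}
$$
where
$$
\Lambda:=(1+g\xi)(\zeta_1+2b-b\xi)+2\kappa\xi(\zeta_1+b\xi),\qquad \Pi:=(\zeta_1+b\xi)^2-1+\xi .
$$
At $m=m_*$ we have
$$
b=\frac1{k\omega}-\frac{\omega}{1+\omega}<0,\qquad c:=1+2b=\frac2{k\omega}+\frac{1-\omega}{1+\omega}\in(0,1), \tag{4.5}
$$
together with $\Lambda(0)=c$ and $\Pi=\xi(c+b^2\xi)$.

The point $P_2$ is $(\xi,n)=(-\delta,0)$, and $Y^2=X$ there. Hence $\Pi=(\xi+\delta)\Pi_1$, where $\Pi_1$ is analytic in $(\xi,\delta)$ and $\Pi_1(0,0)=c$. We now perform the blow-up
$$
x:=\xi+\delta,\qquad n=x(x-\delta)\,y . \tag{4.6}
$$

**Lemma 4.2 (Normal form).** *The substitution (4.6) transforms (4.4) into an equation (2.1) that satisfies condition (i), with $\lambda=c/(2\kappa)$.*

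*Proof.* Dividing (4.4) by $n$ gives
$$
H=\frac{\Lambda-\kappa\Pi_1/y-x(x-\delta)\big(1+(g+\kappa)\xi\big)y}{2(1-\xi)(1+g\xi)}-(2x-\delta)y .
$$
In particular, $H(0,y,0)=\frac c2(1-\kappa/y)$. ∎

### 4.3. The orbit issuing from $Z=0$

**Lemma 4.3 (The critical orbit).** *Near $Z=0$, equation (1.2) has an odd analytic solution that depends analytically on $m$. For $m=m_*$, this solution exists on $(0,1)$ and satisfies $N>0$ and $0<w<\omega$. As $Z\to1^-$, it tends to $P_1$, and $n/\xi^2\to\kappa$.*

*Proof.* With $t=Z^2$ and $v=Z\varphi(t)$, equation (1.2) becomes
$$
2t\varphi'=m-(k+1)\varphi+O(t).
$$
The required $\varphi$ is the analytic unstable manifold of the hyperbolic saddle $(t,\varphi)=(0,m/(k+1))$. As $Z\to0$, both $w/Z$ and $N$ tend to $A/(k+1)>0$.

Let $m=m_*$. If $N\ge0$, $w>0$ and $\zeta>1$, then $N(w,1)>0$, so $w<\omega$ by Lemma 4.1. At a first zero of $N$ we would have $dw/ds=0$ and
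$$
\frac{dN}{ds}=kw(\zeta^2-1)>0,
$$
which is impossible. Thus the curve $N=0$ is a barrier, the solution exists for all $s>0$, and $w$ increases to a limit $w_\infty\le\omega$. If $w_\infty<\omega$, then (4.2) bounds $dw/ds$ below by a positive constant for large $s$. Hence $w_\infty=\omega$.

The orbit therefore converges to a semi-hyperbolic equilibrium and is not on its stable manifold $\zeta=1$. By the local theory of such equilibria [6, Theorem 2.19], it lies on a smooth center manifold. That manifold is tangent to $n=0$, so $n=O(\xi^2)$. The terms of order $\xi^2$ in (4.4) give $n=\kappa\xi^2+O(\xi^3)$. ∎

Fix a small $x_1>0$. The critical orbit crosses $x=x_1$ transversally, so the orbits for nearby $m$ cross it as well. Written in the variables (4.6), they form a family $y_\delta$ that satisfies condition (ii).

## 5. Divergence of the center manifold

In this section $m=m_*$. Write the formal solution as $y=\kappa\nu(\xi)$, where
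$$
\nu=\sum_{j\ge0}\nu_j\xi^j,\qquad \nu_0=1,\qquad \nu^2=\sum_{j\ge0}Q_j\xi^j .
$$
We have $\Lambda=c+\Lambda_1\xi+\Lambda_2\xi^2$, with
$$
\Lambda_1=gc-b+2\kappa,\qquad \Lambda_2=b(2\kappa-g).
$$
Substitute $n=\kappa\xi^2\nu$ in (4.4). The first coefficient satisfies
$$
c\nu_1=4\kappa+b^2-\Lambda_1=b+\frac{\ell}{k^2}, \tag{5.1}
$$
where the second equality follows from (4.5) and $\kappa=1/(k(1-\omega^2))$. For $j\ge2$, with $Q_{-1}=0$,
$$
c\nu_j=\kappa\Big[(j+3)Q_{j-1}+\big((g-1)(j+2)+1\big)Q_{j-2}-(gj-\kappa)Q_{j-3}\Big]-\Lambda_1\nu_{j-1}-\Lambda_2\nu_{j-2}. \tag{5.2}
$$

### 5.1. The case $(d,p)=(6,3)$

**Lemma 5.1.** *For $k=5$ and $\ell=3$, the series $\nu$ diverges.*

*Proof.* Here $g=\frac12$, $\kappa=\frac3{10}$, $\Lambda_1=\frac{11}{10}$ and $\Lambda_2=\frac b{10}$, with
$$
b=\frac12-\frac{3\sqrt3}{10}=-0.0196152\ldots,\qquad c=0.9607695\ldots
$$
Equations (5.1) and (5.2) give the following values, rounded in the last digit.

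| $j$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $\nu_j$ | 0.1045 | −0.1036 | −0.7214 | −2.3637 | −8.1759 | −31.771 | −141.12 |
| $Q_j$ | 0.2090 | −0.1962 | −1.4645 | −4.8674 | −16.696 | −64.240 | |

Put $a_i:=-\nu_i$ for $i\ge2$, and $R_i:=-Q_i$. We claim that
$$
\frac i2\le\frac{a_i}{a_{i-1}}\le\frac{3i}4\qquad(i\ge5). \tag{5.3}
$$
The table gives (5.3) for $i=5,6,7$. Let $j\ge8$ and assume (5.3) for $5\le i<j$. For these $i$,
$$
R_i=2a_i+2\nu_1a_{i-1}-\sum_{l=2}^{i-2}a_la_{i-l}\le\Big(2+\frac{0.42}{i}\Big)a_i . \tag{5.4}
$$

We next bound the sum for $7\le i<j$. If $2\le l\le i/2$, then (5.3) gives
$$
a_{i-l}\le2^l\,\frac{(i-l)!}{i!}\,a_i .
$$
If also $l\ge4$, then $a_l\le0.32\,(3/4)^l\,l!$, by the table and (5.3). Since $\binom il\ge\binom{2l}l$, it follows that
$$
\frac1{a_i}\sum_{l=2}^{i-2}a_la_{i-l}\le
2\left[\frac{4(0.104)}{7\cdot6}+\frac{8(0.722)}{7\cdot6\cdot5}+0.32\sum_{l\ge4}\frac{(3/2)^l}{\binom{2l}l}\right]<0.16 .
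$$
Indeed, the last series starts with $81/1120$ and its consecutive ratios are at most $5/12$, so its sum is less than $1/8$. Thus $R_i\ge1.84\,a_i$ for $7\le i<j$. The table gives $R_5,R_6>0$.

Equation (5.2) now reads
$$
ca_j=0.3\Big[(j+3)R_{j-1}-\frac j2R_{j-2}-\Big(\frac j2-0.3\Big)R_{j-3}\Big]-1.1\,a_{j-1}+\frac{|b|}{10}a_{j-2}.
$$
By (5.4), $R_{j-1}\le2.06\,a_{j-1}$. Discarding the two other terms in brackets, we obtain
$$
c\,\frac{a_j}{a_{j-1}}\le0.618(j+3)-1.1+0.002\le0.72\,j .
$$
For the lower bound, (5.3) and (5.4) give
$$
R_{j-2}+R_{j-3}\le2.1\Big(\frac2{j-1}+\frac4{(j-1)(j-2)}\Big)a_{j-1}.
$$
Therefore
$$
c\,\frac{a_j}{a_{j-1}}\ge0.552(j+3)-1.1-\frac{0.63\,j^2}{(j-1)(j-2)}\ge0.552\,j-0.404\ge\frac j2 .
$$
Since $0.96<c<1$, this proves (5.3) for $i=j$. Hence $a_j$ grows at least like a constant times $2^{-j}j!$. ∎

### 5.2. The cases $(d,p)=(5,5)$ and $d=4$, $7\le p\le27$

**Lemma 5.2.** *If $(k,g)=(4,1)$, or if $k=3$ and $\frac32\le g\le\frac{13}2$, then $\nu$ diverges.*

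*Proof.* In these cases
$$
-\tfrac16<b<0,\qquad \tfrac23<c<1,\qquad \kappa\ge\tfrac12,\qquad \kappa\le g\le3\kappa,\qquad g\ge1 .
$$
In particular, $|\Lambda_2|\le\kappa/6$.

We first check that $0<\nu_1<\frac12$. The upper bound follows from (5.1). For $(k,g)=(4,1)$, one has $b=1-3\sqrt2/4$, so $c<0.88$ and $\nu_1>0.07$. For $k=3$,
$$
c\nu_1=\frac1{9\omega^2}+\frac1{3\omega}-\frac\omega{1+\omega}
$$
decreases with $\omega$. At the largest value, $\omega^2=13/15$, it equals $0.0041\ldots>0$. Equation (5.1) now also gives $\Lambda_1\le5\kappa$.

For $j=2$, equation (5.2) yields
$$
c\nu_2\ge\kappa(4g-3)+5\kappa\nu_1-\Lambda_2 .
$$
If $(k,g)=(4,1)$, then $\Lambda_2=0$ and $\nu_2\ge0.675/0.88>3/4$. If $k=3$, then $\nu_2\ge\frac56(4g-\frac{19}6)$. In both cases $\nu_2\ge3g/4$.

We claim that
$$
\nu_j\ge\kappa j\,\nu_{j-1}\qquad(j\ge3). \tag{5.5}
$$
As long as the earlier coefficients are positive, the term containing $Q_{j-2}$ in (5.2) dominates $\Lambda_2\nu_{j-2}$. Hence
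$$
c\nu_j\ge\kappa\big[(j+3)Q_{j-1}-gj\,Q_{j-3}-5\nu_{j-1}\big]. \tag{5.6}
$$
For $j=3$, the right-hand side is at least $\kappa(7\nu_2-3g)\ge3\kappa\nu_2$, which gives (5.5).

Let $j\ge4$, and assume (5.5) for the smaller indices. Then
$$
\nu_{i+2}\ge2g\,\nu_i\qquad(1\le i\le j-3).
$$
For $i=1$ this follows from $\nu_3\ge9g/8$ and $\nu_1<\frac12$. For $i\ge2$ it follows from $12\kappa^2\ge2g$.

In each product $\nu_i\nu_{i'}$ of $Q_{j-3}$, raise the larger index by two, choosing the second index in case of a tie. This maps the terms of $Q_{j-3}$ injectively to terms of $Q_{j-1}$, so $Q_{j-1}\ge2g\,Q_{j-3}$. Since $Q_{j-1}\ge2\nu_{j-1}$, inequality (5.6) gives
$$
c\nu_j\ge\kappa\Big[\Big(\frac j2+3\Big)Q_{j-1}-5\nu_{j-1}\Big]\ge\kappa(j+1)\nu_{j-1}.
$$
This proves (5.5), and hence the divergence. ∎

## 6. Proofs of Theorems 1.1 and 1.2

### 6.1. Proof of Theorem 1.2

Every pair in the theorem has $\beta_*>1$. Lemmas 4.2 and 4.3 give conditions (i) and (ii) of Section 2. Lemmas 5.1 and 5.2 give condition (iii).

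Let $\delta=\delta_j$ be given by Theorem 2.1, with $j$ large. The corresponding exponents $\beta_j$ lie in $(1,\beta_*)$ and tend to $\beta_*$. We follow the solution of Lemma 4.3 in four steps.

*Step 1: the sonic point.* Up to the section $x=x_1$, the solution is regular and satisfies $N>0$ and $0<w<\omega$. By Theorem 2.1(b), it continues analytically as a function of $w$ up to $x=x_*$, where $\omega<w<w_2$. On this part, (4.3) and (4.6) give
$$
\frac{d\zeta}{dw}=\frac{1-\zeta^2}{k\omega(1-w^2)\,x\,y_\delta(x)} .
$$
The denominator is positive, also at $P_1$. Thus $\zeta>1$ persists and $d\zeta/dw<0$. Consequently $w$ and $v$ are analytic functions of $Z$ across the sonic point, and $dw/dZ>0$ there.

*Step 2: passing the saddle.* The solution $\sigma_\delta$ defines an orbit $\zeta=\zeta_\sigma(w)$ for $\omega<w<w_2$. On it $N<0$, and therefore $\zeta_\sigma>1$ by Lemma 4.1. It tends to $P_2$ as $w\to w_2$. Hence it is the unique separatrix of the saddle $P_2$ in the half-plane $\zeta>1$.

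At $x=x_*$ we have $y_\delta>\sigma_\delta$ and $x(x-\delta)<0$. Our orbit therefore has the smaller value of $N$, and so the larger value of $\zeta$. By uniqueness of solutions it stays above $\zeta_\sigma$. There $N<0$, and $\zeta$ decreases with $w$.

The orbit thus continues up to $w=w_2$. It cannot tend to $P_2$, so it reaches $w=w_2$ with $\zeta>1$.

*Step 3: the light cone $Z=1$.* For $w>w_2$ and $\zeta\ge1$, Lemma 4.1 gives $N\le N(w,1)<0$. By (4.2), the solution exists for all larger $s$, and
$$
\frac d{ds}\operatorname{artanh}w=\frac N{1-\ell w^2}
$$
is eventually bounded below by a positive constant. Hence $1-w$ and $\zeta-1$ decay exponentially in $s$.

The right-hand side of (4.1) is then integrable. Thus $v$ has a limit $v(1)\in(-1,1)$ as $Z\to1^-$. At this point
$$
\Delta_Z=-(\ell-1)(1-v(1))^2\ne0,
$$
so the solution continues analytically across $Z=1$.

*Step 4: the region $Z>1$.* For $Z>1$ and $|v|\le1$,
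$$
(Z-v)^2-(1-Zv)^2=(Z^2-1)(1-v^2)\ge0 .
$$
It follows that $\Delta_Z\le-(\ell-1)Z(Z-v)^2<0$. The lines $v=\pm1$ are solutions in this region. Hence our solution exists for all $Z>1$ and satisfies $|v|<1$. Its odd extension proves assertion (i).

For $0<Z<1$ we have $w>0$, so $v<Z$. For $Z\ge1$ this inequality is immediate. The inequality $Zv<1$ is clear for $Z\le1$. At a first point with $Zv=1$, equation (1.2) would give
$$
(Zv)'=\frac{1-\beta}Z<0,
$$
which is impossible.

Finally, $\Delta_Z=Z(1-Zv)^2(1-\ell w^2)$ for $0<Z<1$, and $w$ crosses $\omega$ once and transversally. Together with $\Delta_Z<0$ for $Z\ge1$, this proves assertion (ii). ∎

### 6.2. Proof of Theorem 1.1

Let $d_0=6$ if $p=3$, $d_0=5$ if $p=5$, and $d_0=4$ if $p\ge7$. For $p\le27$, Theorem 1.2 verifies the hypothesis of Proposition 2.1 in dimension $d_0$. For $p\ge29$, that hypothesis is the last assertion of the proposition.

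We obtain data $(u_0,u_1)\in C_c^\infty(\mathbb R^{d_0})^2$ whose smooth solution $u$ has a finite lifespan $T$. By the standard continuation criterion [9], $u$ is unbounded on $[0,T)\times\mathbb R^{d_0}$.

Now let $d>d_0$, and write points of $\mathbb R^d$ as $(x,x')$ with $x\in\mathbb R^{d_0}$. Choose $\eta\in C_c^\infty(\mathbb R^{d-d_0})$ equal to one on $|x'|\le T+1$, and take the data $\eta(x')(u_0,u_1)(x)$.

By finite speed of propagation, the resulting solution equals $u(t,x)$ for $|x'|\le1$ and $t<T$, as long as it exists. Its lifespan is therefore at most $T$, and the continuation criterion shows that it becomes unbounded. ∎
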